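\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\St}{\on{St}}
\newcommand{\tr}{\on{tr}}
\renewcommand{\Re}{\on{Re}}
\renewcommand{\Im}{\on{Im}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\f}{\mathfrak}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Holomorphy of adjoint $L$ functions for $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
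Throughout, $F$ is a number field, $\A$ is its adele ring, and Hecke characters are unitary. Let $\pi$ be a globally generic cuspidal automorphic representation of the split group $G_2$ over $F.$ The dual group $G_2(\C)$ has two fundamental representations: the standard representation $V,$ of dimension $7,$ and the adjoint representation $\Ad,$ of dimension $14.$ The theta correspondence of \cite{GRS}, followed by the transfer of \cite{CKPSS}, attaches to $\pi$ an automorphic representation $\Pi$ of $GL_7(\A).$ We consider the principal case, in which $\Pi$ is cuspidal. (In the other cases $\pi$ should come from a smaller group, and we do not treat them.) Since $\wedge^2V=V\oplus \Ad,$ for each Hecke character $\chi$ we have
\begin{equation}\label{eq: def of Ad}
L(s,\pi,\Ad\otimes\chi)=\frac{L(s,\Pi,\wedge^2\otimes\chi)}{L(s,\Pi\otimes\chi)}.
\end{equation}
All $L$ functions are complete unless they carry a superscript $S,$ and at the ramified and archimedean places we take \eqref{eq: def of Ad} as a definition. The numerator and denominator are entire. Langlands' conjectures predict that the quotient is entire as well, so that every zero of the denominator should be a zero of the numerator.

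The same question for $GL_n$ asks whether $L(s,\chi)$ divides $L(s,\pi\times\wt\pi\otimes\chi).$ For $n=2$ it was answered by Gelbart and Jacquet \cite{GeJa}, following Shimura. For $n=3,$ Ginzburg's integral \cite{Gi} and the method of Ginzburg and Jiang \cite{GiJi} led to the results of Hundley \cite{H} and of Hundley and Zhang \cite{HZ} in the half plane $\Re(s)\ge\frac12.$ Yang \cite{Y} treated the complete $L$ function for $n\le4,$ using the trace formula of Jacquet and Zagier \cite{JZ}. That formula relates the problem to the holomorphy of Artin $L$ functions, of which proofs have recently been announced (see \cite{Liu} and the history given there; we make no use of them). For groups of type $B_2$ the adjoint $L$ function is on the Langlands--Shahidi list. For $G_2$ it is not. Moreover, the divisor in \eqref{eq: def of Ad} has degree $7$ and varies with $\pi.$ We know of no integral representation for this $L$ function, and of no earlier general result on its poles inside the critical strip.

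Theorem \ref{thm: main} is the main result of this paper. It says that \emph{the complete $L$ function \eqref{eq: def of Ad} is entire whenever $\chi$ is not a power of the absolute value, and that for $\chi=1$ it is entire as soon as $\Pi$ is tempered at a single unramified place} (one at which its Satake parameter lies in $G_2(\C)$). With no hypothesis on $\Pi,$ the untwisted function is holomorphic outside the real intervals $(0,\frac13]$ and $[\frac23,1).$ We have not excluded a pole in these intervals for a representation that violates both the Riemann hypothesis and, at every such place, the Ramanujan conjecture. If $F$ is totally real and $\Pi$ is regular algebraic, there is no exception.

The proof rests on a general divisibility theorem, theorem \ref{thm: divisibility}: for suitable Levi subgroups of corank two in $E_8,$ a pole of one Langlands--Shahidi $L$ function forces a second one to divide a third. As another application, theorem \ref{thm: GL4} shows that \emph{the degree $20$ $L$ function}
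$$
L(s,\tau,r_{20}\otimes\chi)=\frac{L(s,\wedge^2\tau\times\tau\otimes\chi)}{L(s,\tau,\wedge^3\otimes\chi)}
$$
\emph{is entire for every $\chi$ and every unitary cuspidal representation $\tau$ of $GL_4(\A)$ which is not essentially self-dual.} Here $r_{20}$ has highest weight $(2,1,0,0).$ A third application, related to the degree $26$ $L$ function of $F_4,$ is given in remark \ref{rmk: E6}.

Here is the idea in the case of $G_2.$ The group $E_8$ has a Levi subgroup of type $A_6,$ so $\Pi$ and $\chi$ give an Eisenstein series in two variables $x,y.$ It has a pole along $x=1,$ caused by the exterior cube $L$ function of $\Pi.$ The residue has six terms in its constant term. The last of them contains the factor $L(1+y,\pi,\Ad\otimes\chi),$ and the other five are holomorphic for $-\frac12\le\Re(y)<0.$ A pole of the adjoint $L$ function therefore produces an automorphic form with only one exponent, and this form turns out to be square integrable. Self-adjointness then shows that, after a shift, the pole is real and $\chi^2=1.$ Real poles are studied by a unitarity argument at the unramified places.

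The use of unitarity of residual representations to exclude poles is due to Kim \cite{K1,K2} and to Kim and Shahidi \cite{KS}, in the setting of a maximal parabolic subgroup. Lemma \ref{lem: rank one} is theirs, and lemma \ref{lem: nonvanishing} is a form of a lemma of Y.~Zhang \cite{Z}. We include short proofs of both. The residue along $x=1$ is induced from the residual representation of $E_7$ that Hundley and Liu \cite{HL} use for descent to $G_2.$ It is also familiar, for instance from \cite{MW89}, that $L$ functions in the denominators of constant terms cancel after one takes residues. In the familiar cases the cancellation is visible in the formulas. We deduce a cancellation which is not visible from the fact that it cannot fail.

\section{Intertwining operators and Eisenstein series on $E_8$}

\subsection{Levi subgroups of corank two}
Let $G$ be the split group of type $E_8$ over $F,$ with a fixed Borel subgroup and maximal torus, and let $\check G=E_8(\C).$ The Weyl group $W$ contains $-1.$ We identify roots with coroots by means of the invariant form $(\ ,\ ).$ Thus the fundamental weight $\varpi_\gamma$ attached to a simple root $\gamma$ is both a character of the torus of $G$ and a cocharacter of $\check G.$

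Fix distinct simple roots $\alpha,\beta,$ and let $P$ be the standard parabolic subgroup whose Levi subgroup $M$ omits exactly these two. For $(a,b)\ne(0,0),$ let $r_{a,b}$ be the representation of $\check M$ on the sum of the root spaces whose roots contain $\alpha$ and $\beta$ with coefficients $a$ and $b.$ If it is nonzero, it is irreducible, and we call $(a,b)$ a \emph{relative root}. The positive relative roots lie on rays $\rho_1,\dots,\rho_m,$ which we order by increasing $b/a.$ Thus $(1,0)\in\rho_1$ and $(0,1)\in\rho_m.$ Each ray $\rho$ determines a Levi subgroup $M_\rho$ of $G$ in which $M$ is maximal.

Let $\sigma$ be a unitary, globally generic, cuspidal representation of $M(\A).$ Write $[x,y]=x\varpi_\alpha+y\varpi_\beta.$ For $\lambda=[x,y],$ let $\sigma_\lambda$ be the corresponding unramified twist, and let $I(\lambda)$ be the normalized $K$-finite induced representation of $G(\A).$ We always use flat sections. We write $L(s,r_{a,b})$ for the complete $L$ function of $\sigma$ and $r_{a,b}$ defined by Shahidi \cite{Sh90,ShBook}. It is meromorphic and satisfies the usual functional equation. Our convention for Satake parameters is the one for which $r_{a,b},$ rather than its dual, occurs in constant terms. The character $\det r_{a,b}$ of $\check M$ attaches to $\sigma$ a Hecke character $\det r_{a,b}(\sigma).$

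\subsection{Normalization of intertwining operators}
Let $W(M)$ be the set of $w\in W$ which send the simple roots of $M$ to simple roots. Its elements correspond to the chambers cut out of the plane by the relative roots. Hence the rays made negative by such a $w$ form an initial or a final segment of $\rho_1,\dots,\rho_m.$ Let $w_j$ be the element for which they are $\rho_1,\dots,\rho_j.$ Then $w_m\in(-1)\cdot W_M,$ so $w_m$ normalizes $M$ and $w_m\lambda=-\lambda.$

For $w\in W(M)$ the global intertwining operator factors as
\begin{equation}\label{eq: normalization}
M(w,\lambda)=c(w,\lambda)\bigotimes_vN_v(w,\lambda),\qquad
c(w,\lambda)=\prod_{(a,b)}\frac{L(ax+by,r_{a,b})}{\ve(ax+by,r_{a,b})\,L(1+ax+by,r_{a,b})}.
\end{equation}
The product is over the positive relative roots made negative by $w.$ At an unramified place, $N_v$ sends the spherical vector to a holomorphic, nowhere vanishing multiple of the spherical vector.

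We recall the local facts that we need. They hold for any Levi subgroup of a split group. Being generic, $\sigma_v$ is fully induced from a twist $\delta_\nu$ of a tempered generic representation $\delta$ of a Levi subgroup $M_0$ \cite{V,HM,HO}. Its local factors are defined in terms of $\delta_\nu,$ and $N_v(w,\lambda)$ is one of the normalized operators $R_{Q'|Q}(\delta_{\mu}),$ where $\mu=\nu+\lambda$ and $Q,Q'$ are parabolic subgroups with Levi $M_0.$ The $L$ factors of $\delta$ have no poles in $\Re(s)>0$ \cite{HO}. By \cite[Theorem 7.9]{Sh90} and \cite{A}, together with Langlands' results on standard modules, we have:
\begin{enumerate}
\item $R_{Q''|Q}=R_{Q''|Q'}R_{Q'|Q};$
\item $R_{Q'|Q}$ is holomorphic at $\mu$ if $\Re\mu$ is nonnegative on the coroots of $Q$ which are not coroots of $Q';$
\item $R_{\ol Q|Q}(\delta_\mu)\ne0$ if $\Re\mu$ lies in the closed positive chamber of $Q.$
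\end{enumerate}

\begin{lem}\label{lem: nonvanishing}
Let $\lambda$ vary along a complex line which is not contained in the polar set of $N_v(w,\cdot),$ and let $\lambda_0$ be a point of the line. Then there is a vector $f_v$ such that $N_v(w,\lambda)f_v$ either has a pole or is nonzero at $\lambda_0.$
\end{lem}
\begin{proof}
Choose $Q_1$ with $\Re(\nu+\lambda_0)$ in its closed positive chamber, and write
$R_{\ol Q_1|Q_1}=R_{\ol Q_1|Q'}\,R_{Q'|Q}\,R_{Q|Q_1}.$
At $\lambda_0$ the outer factors on the right are holomorphic by (2), and the left side is nonzero by (3). So the middle factor cannot vanish on every $K_v$-type.
\end{proof}

\subsection{Poles of intertwining operators: rank one case}
Suppose that $M$ is a maximal Levi subgroup of a split group $H,$ and let $r_1,\dots,r_k$ be the associated representations of $\check M.$ We call $(H,\sigma)$ \emph{symmetric} if $N_H(M)/M$ has a nontrivial element, and this element fixes $\sigma_\lambda$ for some imaginary $\lambda.$ Such an element carries $r_1$ to its dual. So in the symmetric case $\det r_1(\sigma)^2$ is a power of $|\ |.$ We call a ray $\rho$ symmetric or asymmetric according as $(M_\rho,\sigma)$ is.

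Let $z$ be the usual variable for the Eisenstein series on $H.$ By \cite[IV.3.11, IV.3.12]{MW}, in $\Re(z)\ge0$ the Eisenstein series and the intertwining operator have at most simple poles, and have none in the asymmetric case.

\begin{lem}\label{lem: rank one}
Suppose that $(H,\sigma)$ is asymmetric. Then each $L(s,r_i)$ is holomorphic in $\Re(s)\ge\frac12,$ and neither it nor any partial $L$ function $L^S(s,r_i)$ vanishes in $\Re(s)\ge1.$
\end{lem}
\begin{proof}
We use induction on $k.$ For $i\ge2,$ the representation $r_i$ is the first one attached to a split group $H_i,$ whose dual is generated by $\check M$ and the root subgroups of levels divisible by $i$ (cf.\ \cite[Proposition 4.1]{Sh90}). The Weyl group of $H_i$ is contained in that of $H,$ so $(H_i,\sigma)$ is asymmetric, and the assertions hold for $r_i.$

By lemma \ref{lem: nonvanishing}, $\prod_iL(iz,r_i)/L(1+iz,r_i)$ is holomorphic in $\Re(z)\ge0.$ Hence $L(z,r_1)/L(1+z,r_1)$ is holomorphic in $\Re(z)\ge\frac12.$ Moving left from the domain of convergence, we see that $L(z,r_1)$ is holomorphic there too. Finally, for $S$ large, the Whittaker coefficient of the Eisenstein series is $\prod_iL^S(1+iz,r_i)^{-1}$ times finitely many Jacquet integrals, which can be made nonzero at any given point \cite{ShBook}. So this product of holomorphic functions $L^S(1+iz,r_i)$ has no zero in $\Re(z)\ge0.$ Restoring local factors introduces no zeros.
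\end{proof}

\subsection{Square integrable forms with one exponent}
We need the following consequence of Langlands' spectral theory.

\begin{lem}\label{lem: hermitian}
Let $\phi\neq0$ be a square integrable automorphic form on $G(\A).$ Suppose that its only nonzero cuspidal component is along $P,$ and lies in the representation induced from $\sigma'_\kappa,$ where $\sigma'$ is unitary cuspidal and $\kappa$ is real. Then some $w\in W$ normalizing $M$ satisfies $w\sigma'\cong\sigma'$ and $w\kappa=-\kappa.$
\end{lem}
\begin{proof}
Write $\sigma'_\kappa=\sigma^0_\mu,$ with $\sigma^0$ trivial on the connected real split component of the center of $M.$ Let $W^0$ be the stabilizer of $(M,\sigma^0)$ in $W.$ For a $W^0$-invariant polynomial $p,$ put $g(\lambda)=p(\lambda)e^{(\lambda,\lambda)}.$ By \cite[III.2.1]{MW}, the rule $\theta_\Phi\mapsto\theta_{g\Phi}$ on pseudo-Eisenstein series defines a bounded operator $\Delta(g)$ on the part of $L^2$ with cuspidal support $(M,\sigma^0).$ Its adjoint is $\Delta(g^*),$ where $g^*(\lambda)=\ol{g(-\ol\lambda)}.$ This part of $L^2$ contains $\phi.$

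The inner product $\la\theta_\Phi,\phi\ra$ is the pairing of $\Phi(-\ol\mu)$ with the cuspidal component of $\phi.$ By density, it follows that $\la\Delta(g)\phi,\phi\ra=g(-\ol\mu)\|\phi\|^2.$ The same formula for $g^*$ gives $\la\Delta(g)\phi,\phi\ra=g(\mu)\|\phi\|^2.$ Taking first $p=1$ and then $p$ arbitrary, we get $p(\mu)=p(-\ol\mu)$ for all $p.$ Hence $w\mu=-\ol\mu$ for some $w\in W^0.$ Now take real and imaginary parts.
\end{proof}

\section{A divisibility theorem}
Consider the following three conditions on $M$ and $\sigma.$
\begin{enumerate}
\item[(H1)] $(1,1)$ is a relative root, $(0,2)$ and $(1,2)$ are not, and $\dim r_{1,1}>\dim r_{0,1}.$
\item[(H2)] $c(w_1,[x,y]),$ which depends only on $x,$ has a pole at $x=1.$
\item[(H3)] Each ray other than $\rho_1$ is asymmetric, or else carries a single relative root $(a,b),$ with $\dim r_{a,b}=1$ and $a-\frac b2>1.$
\end{enumerate}
Put
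$$
\mathcal Q(s)=\frac{L(s,r_{1,1})}{L(s,r_{0,1})}.
$$

\begin{thm}\label{thm: divisibility}
Assume (H1), (H2) and (H3). Suppose that $\mathcal Q$ has a pole at a point $s_0$ with $\Re(s_0)\ge\frac12,$ and let $\lambda_0=[1,s_0-1].$ Then:
\begin{enumerate}
\item $\Re(s_0)<1;$
\item the Satake parameters of $\sigma_{i\Im\lambda_0}$ are conjugate in $\check M$ to their inverses;
\item at every finite place $v$ where $\sigma$ is unramified, the spherical constituent of $I_v(\lambda_0)$ is unitary.
\end{enumerate}
\end{thm}
\begin{proof}
By (H3), the rays through $(1,1)$ and $(0,1)$ are asymmetric. So (1) follows from lemma \ref{lem: rank one}. Put $y_0=s_0-1,$ so that $-\frac12\le\Re(y_0)<0.$

By (H1), the only relative roots with $a=1$ are $(1,0)$ and $(1,1).$ Their root spaces generate those with $a\ge1.$ Hence every positive relative root other than $(0,1)$ has $b\le a,$ and
\begin{equation}\label{eq: real parts}
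\Re(a+by_0)\ge a/2.
\end{equation}

\emph{The residue along $x=1.$} The operator $M(w_1,\lambda)$ has at most a simple pole at $x=1.$ By (H2) and lemma \ref{lem: nonvanishing}, the pole of $c(w_1,\lambda)$ is simple and every $N_v(w_1,\lambda)$ is holomorphic at $x=1.$ Each $M(w,\lambda)$ is a product of rank one operators, one for each ray made negative by $w.$ The operator for the ray through $(a,b)$ depends only on $ax+by.$ So at a general point of the line $x=1,$ only the operators $M(w_j,\lambda)$ with $1\le j\le m$ can be singular, and their poles are at most simple.

Let $E(\lambda,f)$ be the Eisenstein series attached to $f\in I(\lambda).$ Its cuspidal components are the sums of the functions $M(w,\lambda)f,$ $w\in W(M),$ and a family of automorphic forms has the same singularities as its cuspidal components \cite[I.4.10, IV.1.9]{MW}. We may therefore define meromorphic functions of $y$ by
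$$
E^*(y,f)=(x-1)E([x,y],f)\big|_{x=1},\qquad M^*_j(y)=(x-1)M(w_j,[x,y])\big|_{x=1}.
$$
The cuspidal components of $E^*(y,f)$ are made up of the terms $M_j^*(y)f,$ $1\le j\le m.$

\emph{The terms with $j<m$ are holomorphic at $y_0.$} Indeed, $M^*_j(y)$ is the composite of $M^*_1,$ which does not depend on $y,$ with the rank one operators for $\rho_2,\dots,\rho_j.$ By \eqref{eq: real parts}, these are evaluated at points with positive real part. For an asymmetric ray there is no pole at such a point. For a ray of the other kind allowed by (H3), we have an intertwining operator for $SL_2$ in its domain of convergence.

\emph{The last term has a pole at $y_0.$} By \eqref{eq: normalization}, up to a holomorphic and nowhere vanishing factor,
$$
M^*_m(y)=\mathcal Q(1+y)\,D(y)\bigotimes_vN_v(w_m,[1,y]),
$$
where
$$
D(y)=\frac{L(y,r_{0,1})}{L(2+y,r_{1,1})}\prod_{a\ge2,\ b\ge1}\frac{L(a+by,r_{a,b})}{L(1+a+by,r_{a,b})}.
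$$
Every $L$ function in $D$ is finite and nonzero at $y_0.$ For $L(y,r_{0,1}),$ this follows from the functional equation and lemma \ref{lem: rank one} for $\wt\sigma.$ The others have arguments of real part at least $1,$ by \eqref{eq: real parts}. They are covered by lemma \ref{lem: rank one}, or else they are Hecke $L$ functions in the domain of convergence.

The line $x=1$ is not in the polar set of $N_v(w_m,\cdot),$ because $N_v(w_1,\cdot)$ is holomorphic there. At the ramified and archimedean places choose $f_v$ as in lemma \ref{lem: nonvanishing}, and at all other places take $f_v$ spherical. Then $M^*_m(y)f$ has a pole at $y_0.$

\emph{Square integrability.} It follows that $E^*(y,f)$ has a pole at $y_0.$ Let $\phi$ be its leading Laurent coefficient. This is a nonzero automorphic form. Its only nonzero cuspidal component comes from $M^*_m,$ and lies in the representation induced from $w_m(\sigma_{\lambda_0}).$ The real part of its exponent is $-\Re\lambda_0.$ By Langlands' criterion \cite[I.4.11]{MW}, $\phi$ is square integrable if $(\Re\lambda_0,\varpi_\alpha)$ and $(\Re\lambda_0,\varpi_\beta)$ are positive. Computing with the Killing form, we find that they are positive multiples of
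$$
\sum_{(a,b)>0}a\,(a+b\Re y_0)\dim r_{a,b}\qquad\text{and}\qquad\sum_{(a,b)>0}b\,(a+b\Re y_0)\dim r_{a,b}.
$$
The first sum is positive by \eqref{eq: real parts}. The only negative term in the second is $\Re(y_0)\dim r_{0,1},$ and by (H1) it is outweighed by $(1+\Re y_0)\dim r_{1,1}.$ So $\phi$ is square integrable.

\emph{Conclusion.} Lemma \ref{lem: hermitian} gives an element $w$ which fixes $w_m(\sigma_{i\Im\lambda_0})$ and sends $\Re\lambda_0$ to its negative. No relative root vanishes on $\Re\lambda_0,$ so its stabilizer in $W$ is $W_M.$ Hence $w\in(-1)\cdot W_M.$ Such an element inverts Satake parameters up to conjugacy in $\check M,$ which proves (2).

If $\sigma$ is unramified at $v,$ then $\phi$ is an eigenfunction of the spherical Hecke algebra at $v,$ with the eigenvalues of $I_v(\lambda_0).$ Since $\phi$ is square integrable, the corresponding spherical function is positive definite. This proves (3).
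\end{proof}

Twisting $\sigma$ by $\chi\circ\varpi_\beta$ twists $r_{a,b}$ by $\chi^b,$ and does not affect (H2).

\begin{cor}\label{cor: general twist}
Assume (H1) and (H2), and fix a finite place $v_0.$ If $\chi$ is sufficiently ramified at $v_0,$ then
$L(s,r_{1,1}\otimes\chi)/L(s,r_{0,1}\otimes\chi)$ is entire.
\end{cor}
\begin{proof}
After the twist, $\det r_{a,b}(\sigma)^2$ is ramified at $v_0$ whenever $b\ge1.$ So (H3) holds, and conclusion (2) of the theorem is false for every $s_0.$ Hence there is no pole in $\Re(s)\ge\frac12.$ Condition (H2) also holds for $\wt\sigma,$ by complex conjugation, and the functional equation gives the rest.
\end{proof}

\begin{rmk}\label{rmk: E6}
Number the simple roots as in Bourbaki, and take $(\alpha,\beta)=(\alpha_7,\alpha_8).$ Let $\sigma$ be a generic cuspidal representation of the adjoint group of type $E_6,$ pulled back to $M,$ and let $J=r_{1,0},$ which has dimension $27.$ After twisting, the representations with $b\ge1$ are $\chi,$ $J^*\otimes\chi,$ $\chi^2,$ $J\otimes\chi,$ $\chi,$ attached to $(3,1),(2,1),(3,2),(1,1),(0,1).$ Suppose that $L(s,J)/L(1+s,J)$ has a pole at $s=1,$ as is expected when $\sigma$ comes from $F_4.$ The same proof shows that $L(s,J\otimes\chi)/L(s,\chi)$ is entire whenever $\chi^{54}$ is not a power of $|\ |.$ For a transfer from $F_4,$ this quotient is the twisted standard $L$ function of degree $26.$
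\end{rmk}

\section{Two Levi subgroups}
\subsection{Coordinates}
The Levi subgroup of $\check G$ which omits $\alpha_2$ is $GL(U)/\mu_3,$ with $U=\C^8.$ The nilradical of the corresponding parabolic subalgebra is
$$\wedge^3U\oplus\wedge^6U\oplus(U\otimes\det U).$$
We take $\alpha_8,\alpha_7,\alpha_6,\alpha_5,\alpha_4,\alpha_3,\alpha_1$ to be $e_1-e_2,\dots,e_7-e_8,$ in this order, and $\alpha_2=e_6+e_7+e_8.$

A block diagonal subgroup of $GL(U)$ maps onto a Levi subgroup $\check M.$ Dually, we get a homomorphism from $M$ to a product of general linear groups, which is an isomorphism on adjoint groups. The center of $M$ is a split torus, so $M$ maps onto its adjoint group on points over $F,$ $F_v$ and $\A.$ Hence cuspidal representations of the general linear groups pull back to irreducible generic cuspidal representations of $M(\A).$

\subsection{The Levi subgroup of type $A_6$}\label{ss: A6}
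Take $(\alpha,\beta)=(\alpha_2,\alpha_8),$ so that $U=\ell\oplus V$ with $\dim\ell=1$ and $\dim V=7.$ The positive relative roots are as follows.
$$
\begin{array}{|c|c||c|c|}\hline
(a,b)&r_{a,b}&(a,b)&r_{a,b}\\\hline
(1,0)&\wedge^3V&(3,2)&\ell^2\otimes\det V\\
(2,0)&\wedge^6V&(1,1)&\ell\otimes\wedge^2V\\
(3,1)&\ell\otimes V\otimes\det V&(0,1)&\ell\otimes V^*\\
(2,1)&\ell\otimes\wedge^5V&&\\\hline
\end{array}
$$
We say that a cuspidal representation $\Pi$ of $GL_7(\A)$ is \emph{of type $G_2$} if almost all of its Satake parameters $t_v$ are conjugate into $G_2(\C)\subset SL(V).$ It is then self-dual, with trivial central character. Let $S_\Pi$ be the finite set of places which are archimedean, or at which $\Pi$ is ramified, or at which $t_v$ is not conjugate into $G_2(\C).$

Let $\sigma$ be the pullback of $\chi\boxtimes\Pi.$ Then $\mathcal Q(s)$ is the right side of \eqref{eq: def of Ad}, which we denote from now on by $L(s,\Pi,\Ad\otimes\chi).$ The local factors of its numerator and denominator are those given by the local Langlands correspondence \cite{ShBook,She}. So wherever the parameter of $\Pi_v$ factors through $G_2(\C),$ the local factor of the quotient is the expected one.

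\begin{prop}\label{prop: A6}
If $\Pi$ is of type $G_2,$ then $\sigma$ satisfies (H1), (H2) and (H3) for every $\chi.$ Moreover, $L^S(s,\Pi,\wedge^2\otimes\chi)$ and $L^S(s,\Pi\otimes\chi)$ are holomorphic and nonzero in $\Re(s)\ge1.$
\end{prop}
\begin{proof}
(H1) is clear from the table. For the rays through $(3,1),(2,1),(1,1),(0,1),$ the group $M_\rho$ has type $A_7,D_7,D_7,A_7,$ respectively. In each of these, $M$ is its own normalizer, so the four rays are asymmetric. The ray through $(3,2)$ is of the second kind allowed in (H3). This proves (H3), and lemma \ref{lem: rank one} gives the last assertion.

As representations of $G_2(\C),$ we have $\wedge^3V=V\oplus\Sym^2V$ and $\wedge^6V=V.$ With $S=S_\Pi,$ it follows that $L^S(x,r_{2,0})=L^S(x,\Pi)$ and
$$
L^S(x,r_{1,0})=\frac{L^S(x,\Pi)\,L^S(x,\Pi\times\wt\Pi)}{L^S(x,\Pi,\wedge^2)}.
$$
By \cite{JS} and the last assertion, this function has a pole at $x=1$ and is finite at $x=2.$ So the part of $c(w_1,\lambda)$ outside $S$ has a pole at $x=1.$ The exponents of each unitary generic representation $\Pi_v$ lie in $(-\frac12,\frac12)$ and sum to zero. Hence the local factors $L_v(2,r_{1,0})$ and $L_v(3,r_{2,0})$ are finite, and (H2) follows.
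\end{proof}

\subsection{The Levi subgroup of type $A_3\times A_3$}\label{ss: A3A3}
Take $(\alpha,\beta)=(\alpha_5,\alpha_2),$ so that $U=V_1\oplus V_2$ with $\dim V_i=4.$ The table is now the following.
$$
\begin{array}{|c|c||c|c|}\hline
(a,b)&r_{a,b}&(a,b)&r_{a,b}\\\hline
(1,0)&V_1\otimes V_2^*&(3,2)&\wedge^3V_1\otimes\wedge^3V_2\\
(3,1)&\wedge^3V_1&(4,3)&V_2\otimes\det U\\
(2,1)&\wedge^2V_1\otimes V_2&(1,1)&V_1\otimes\wedge^2V_2\\
(4,2)&\det V_1\otimes\wedge^2V_2&(2,2)&\wedge^2V_1\otimes\det V_2\\
(5,3)&V_1\otimes\det U&(0,1)&\wedge^3V_2\\\hline
\end{array}
$$
Let $\tau$ be a unitary cuspidal representation of $GL_4(\A),$ and let $\sigma$ be the pullback of $\tau\boxtimes\tau,$ twisted by $\chi\circ\varpi_\beta.$ Since $\C^4\otimes\wedge^2\C^4=r_{20}\oplus\wedge^3\C^4,$ we have $\mathcal Q(s)=L(s,\tau,r_{20}\otimes\chi).$ By \cite{K3,He}, its local factors are the ones given by the local Langlands correspondence. We call $\tau$ \emph{essentially self-dual} if it is isomorphic to a twist of $\wt\tau.$

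\begin{prop}\label{prop: A3A3}
If $\tau$ is not essentially self-dual, then $\sigma$ satisfies (H1), (H2) and (H3) for every $\chi.$
\end{prop}
\begin{proof}
(H1) is clear. Up to an $\ve$ factor, $c(w_1,\lambda)=L(x,\tau\times\wt\tau)/L(1+x,\tau\times\wt\tau),$ which gives (H2).

Suppose that a ray other than $\rho_1$ is symmetric. The Weyl element in question induces an automorphism of $\check M$ which carries the first representation on the ray to its dual. On $SL(V_1)\times SL(V_2),$ that representation is $V_i,$ or $V_i^*,$ or $V_i\otimes\wedge^2V_{3-i},$ or $V_1^*\otimes V_2^*.$ In each case the automorphism must carry some $V_i$ to some $V_j^*.$ Hence it carries one of $r_{5,3},r_{4,3}$ to the dual of one of them, tensored with a character of $\check M.$ Since it fixes a twist of $\sigma,$ the Satake parameters of $\tau$ are those of a twist of $\wt\tau.$ By strong multiplicity one, this contradicts the hypothesis.
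\end{proof}

\section{Nonunitarity of unramified representations}
We keep the notation of section \ref{ss: A6}. Our aim is to find out what conclusion (3) of theorem \ref{thm: divisibility} says about the Satake parameters of $\Pi.$

\subsection{A nilpotent element and its centralizer}
Let $\theta=\varpi_\beta,$ which is the highest root, and let $h=2\varpi_\alpha-3\varpi_\beta.$ Then $h$ is orthogonal to $\theta.$ On $r_{a,b}$ these two elements act by $2a-3b$ and $b,$ respectively. Embed $G_2(\C)$ in $SL(V)\subset\check M.$ It fixes a line in each of $r_{1,0}$ and $r_{-1,0},$ and the Killing form pairs these lines nontrivially. Their bracket is therefore nonzero. It is $G_2$-invariant, hence central in the Lie algebra of $\check M,$ and it is orthogonal to $\theta.$ So we obtain an $\f{sl}_2$-triple $(e,h,e^-).$ The triple is centralized by
$$C=G_2(\C)\times SL_2(\C),$$
where the second factor is attached to the root $\theta.$

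Let $S_d$ be the irreducible representation of dimension $d$ of the triple. Counting weights in the table of section \ref{ss: A6} gives $\f e_8=\bigoplus_dU_d\otimes S_d,$ where, as representations of $C,$
\begin{equation}\label{eq: decomposition}
U_1=\f g_2\oplus\f{sl}_2,\quad U_2=\f g_2\otimes\C^2,\quad U_3=\Sym^2V,\quad U_4=V\otimes\C^2,\quad U_5=V.
\end{equation}
(The dimensions are $17+56+84+56+35=248.$) Let $T_C$ be a maximal torus of $C$ containing $\theta(\C^\times),$ and let $\check L$ be its centralizer in $\check G.$

\begin{lem}\label{lem: centralizer}
The group $C$ is the full centralizer of the triple. The element $e$ is regular nilpotent in the Lie algebra of $\check L,$ and $T_C$ is the center of $\check L.$
\end{lem}
\begin{proof}
By \eqref{eq: decomposition}, $C$ is the identity component of the centralizer. All automorphisms of $C$ are inner, so it is enough to consider an element $g$ which centralizes both $C$ and the triple. As $g$ centralizes $h$ and $\theta,$ it lies in $\check M.$ As it centralizes $G_2(\C),$ it is central in $\check M,$ by Schur's lemma. As it fixes $e,$ it lies in $\theta(\C^\times)\subset C.$

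The zero weight spaces of $T_C$ in $U_1,\dots,U_5$ have dimensions $3,0,4,0,1.$ So the centralizer of $e$ in the Lie algebra of $\check L$ has dimension $8,$ and $e$ is regular there. The center of $\check L$ lies in $C$ and centralizes $T_C,$ so it equals $T_C.$
\end{proof}

\subsection{A necessary condition for unitarity}
Let $k$ be a $p$-adic field with residue field of order $q.$

\begin{prop}\label{prop: local}
Let $t\in G_2(\C)$ be semisimple, with all of its eigenvalues on $V$ of absolute value less than $q^{1/2}.$ Let $\epsilon=\pm1$ and $0<c\le\frac12.$ Suppose that the spherical representation of $G(k)$ with Satake parameter
$t\cdot\theta(\epsilon q^{3/2-c})\cdot q^{h/2}$
is unitary. Then $\epsilon\Ad(t)$ has a real eigenvalue on $\f g_2$ which is at least $q^c.$
\end{prop}
\begin{proof}
Suppose that there is no such eigenvalue. Put $p=\frac32-c$ and $z=t\,\theta(\epsilon q^p).$ We may assume that $z\in T_C.$ Write $z=z_0q^\nu,$ with $z_0$ compact and $\nu$ real, and put $z_u=z_0q^{u\nu}$ for $0\le u\le1.$

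Let $L$ be the Levi subgroup of $G$ dual to $\check L.$ By lemma \ref{lem: centralizer}, $z_u$ defines an unramified character of $L(k).$ Let $\St_u$ be the twist of the Steinberg representation by this character. Its parameter is given by $z_u$ and the triple, and by multiplicativity \cite[Theorem 3.5]{Sh90} its local factors are the Artin factors of this parameter. Let $L'\supset L$ be the centralizer of $\nu,$ and let $P'$ be the parabolic subgroup with Levi $L'$ for which the twist is positive when $u>0.$ Induce $\St_u$ to $L'(k),$ and then to $G(k)$ through $P'.$ Call the result $X_u.$ Let $\ol X_u$ be defined in the same way with the opposite of $P'.$

\emph{Step 1: $X_0$ is irreducible.} An element normalizing $\check L$ can be modified by an element of $\check L$ so as to centralize the triple. So by lemma \ref{lem: centralizer}, $N_G(L)/L$ is the Weyl group of $C.$ The stabilizer of $\St_0$ is the stabilizer of $z_0.$ Since $C$ is simply connected, it is generated by the reflections in the roots of $C$ which are trivial on $z_0.$ The root space of such a root is a trivial summand for the parameter of $\St_0.$ It gives a pole at $0$ of one of the corresponding rank one $L$ factors, so the rank one Plancherel measure vanishes \cite[Corollary 3.6]{Sh90}. Thus the $R$-group is trivial, and $X_0$ is irreducible \cite{Si}.

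In particular, $X_u$ is a standard module with generic tempered data for $u>0.$ The intertwining operator $J_u:X_u\to\ol X_u$ is analytic and nonzero for $u>0,$ and its image is the Langlands quotient.

\emph{Step 2: the local coefficient.} Let $\Omega_u$ and $\ol\Omega_u$ be the Whittaker functionals on $X_u$ and $\ol X_u$ given by Jacquet integrals. They are analytic in $u$ and never zero. By Shahidi's formula for the local coefficient \cite[Theorem 3.5]{Sh90},
\begin{equation}\label{eq: local coefficient}
\ol\Omega_u\circ J_u=\kappa(u)\,\Omega_u,
\end{equation}
where, for $u>0,$ the function $\kappa$ has the same zeros, with the same multiplicities, as
$$
\prod_{d=1}^5\det\big(1-q^{-(d+1)/2}z_u\,\big|\,U_d\big).
$$
(The formula involves only the eigenvalues of $z_u$ of absolute value greater than $1.$ The others contribute no zeros.)

Let $0<u\le1.$ The eigenvalues of $z_u$ on $\f g_2,$ $U_3$ and $U_5$ have absolute value less than $q,$ and those on $U_4$ have absolute value less than $q^2.$ So they contribute no zeros. An eigenvalue on $U_2$ has the form $\epsilon\omega q^{u(\eta\pm p)},$ where $\omega q^\eta$ is an eigenvalue of $\Ad(t),$ with $|\omega|=1$ and $\eta$ real. If it equals $q^{3/2},$ then $\epsilon\omega=1$ and $\eta\ge c,$ which we have excluded. There remains $\f{sl}_2,$ which gives the factor $1-q^{2up-1}.$ Hence $\kappa$ has exactly one zero in $(0,1].$ It is at $u_0=1/(2p)<1,$ and it is \emph{simple}.

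For $u\ne u_0$ in $(0,1],$ \eqref{eq: local coefficient} shows that the Langlands quotient of $X_u$ is generic. So $X_u$ is irreducible \cite{HM,HO}, and $J_u$ is an isomorphism.

\emph{Step 3: Hermitian forms.} By the theorems of Barbasch and Moy \cite{BM89,BM93,BM94}, the Iwahori--Matsumoto involution preserves unitarity, and takes the spherical constituent of an unramified principal series of $G(k)$ to its generic constituent. For our Satake parameter, the generic constituent is $X_1.$ So $X_1$ is unitary.

In particular $X_1$ is Hermitian. By uniqueness in the Langlands classification, some Weyl element normalizes $L',$ fixes the tempered data, and sends $\nu$ to $-\nu.$ It identifies $\ol X_u$ with the Hermitian dual of $X_u,$ by a pairing $\la\ ,\ \ra$ which is independent of $u$ in the compact picture. Thus $B_u(f,f')=\la J_uf,f'\ra$ is an invariant sesquilinear form on $X_u.$

Multiply $J_u$ by a power of $u,$ so that it is analytic and nonzero at $u=0$ as well. By irreducibility, $B_u$ is proportional to its conjugate transpose. After multiplying by an analytic function of absolute value $1,$ we may assume that $B_u$ is Hermitian. These changes do not affect the zeros of $\kappa$ in $(0,1].$ The forms $B_0$ and $B_1$ are definite, because $X_0$ and $X_1$ are irreducible and unitary. For $u\ne u_0$ the form $B_u$ is nondegenerate, so by continuity it is definite. The sign is the same on both sides of $u_0,$ since otherwise $B_{u_0}$ would be zero. We may thus assume that $B_u\ge0$ for all $u.$

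\emph{Step 4: a contradiction.} Let $Y$ be the kernel of $J_{u_0},$ and let $J'$ be the derivative of $J_u$ at $u_0.$ For $f\in Y,$ the function $B_u(f,f)$ has a minimum at $u_0.$ So $\la J'f,f\ra=0,$ and by polarization $J'Y$ is orthogonal to $Y.$ Since $B_{u_0}$ is Hermitian, the orthogonal of $Y$ is the image of $J_{u_0}.$ By \eqref{eq: local coefficient}, $\ol\Omega_{u_0}$ vanishes on this image. Differentiating \eqref{eq: local coefficient}, we obtain
$$
\kappa'(u_0)\,\Omega_{u_0}(f)=\ol\Omega_{u_0}(J'f)=0\qquad(f\in Y).
$$
Since $\kappa'(u_0)\ne0,$ the functional $\Omega_{u_0}$ descends to $X_{u_0}/Y.$ So the image of $J_{u_0}$ is a generic submodule of $\ol X_{u_0}.$ The quotient by this submodule is also generic, because $\ol\Omega_{u_0}$ descends to it. This is impossible, as the twisted Jacquet functor is exact and takes $\ol X_{u_0}$ to a space of dimension one.
\end{proof}

\subsection{Satake parameters on average}
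The conclusion of proposition \ref{prop: local} fails if $t$ is tempered. In the absence of the Ramanujan conjecture, we have the following substitute.

\begin{prop}\label{prop: average}
Let $\Pi$ be of type $G_2,$ let $\chi^2=1,$ and let $0<c\le\frac12.$ Suppose that, for almost all $v,$ the operator $\chi(v)\Ad(t_v)$ has a real eigenvalue which is at least $q_v^c.$ Then $\chi=1$ and $c\le\frac13.$
\end{prop}
\begin{proof}
Here $\chi(v)$ is the value at a uniformizer. We discard finitely many places, so that the hypothesis holds at all that remain, and $q_v^c>2.$ The eigenvalues of $t_v$ on $V$ can be written as $1,x_1^{\pm1},x_2^{\pm1},x_3^{\pm1},$ with $x_1=x_2x_3$ and $|x_2|\ge|x_3|\ge1.$ Those of $\Ad(t_v)$ are $1,1$ and
$$
x_1x_2;\qquad x_1x_3,\ x_1,\ x_2,\ x_2/x_3;\qquad x_3,
$$
together with the inverses of these six. Both lists are stable under complex conjugation, since $\Pi$ is unitary and self-dual. So $a_v=\tr t_v$ and $b_v=\tr\Ad(t_v)$ are real. Put $X_v=|x_1|.$ By the hypothesis and \cite{JS}, we have $q_v^c\le X_v^2<q_v.$

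Call $v$ \emph{special} if $X_v>600(1+|a_v|).$ Suppose that this is so. Since
$a_v=(1+x_2)(1+x_3)+x_1^{-1}+x_2^{-1}+x_3^{-1},$
we get $|1+x_2^{-1}|\,|1+x_3^{-1}|<\frac1{200}.$ As $|x_2|\ge X_v^{1/2}>2,$ it follows that $|1+x_3^{-1}|<\frac1{100}.$ Thus $x_1x_2$ equals $-x_1^2,$ and each of the four middle eigenvalues equals $\pm x_1,$ with relative error less than $\frac1{30}.$ The eigenvalue $x_1x_2$ is the only one of its absolute value, so it is real. We conclude that at a special place:
\begin{enumerate}
\item $|\tr t_v^2|\ge X_v^2,$ $\ |b_v|\ge\frac12X_v^2,$ and $b_v$ has the sign of $x_1x_2;$
\item if $b_v>0,$ then $x_1$ is close to the imaginary axis, the middle eigenvalues are not real, and so $\Ad(t_v)$ has no real eigenvalue below $-2;$
\item if $b_v<0,$ then every positive eigenvalue of $\Ad(t_v)$ is less than $2X_v.$
\end{enumerate}

By \cite{JS}, the series $\sum_{v}\sum_{n\ge1}|\tr t_v^n|^2/(nq_v^{ns})$ converges for $s>1.$ We have $X_v^4\le|\tr t_v^2|^2$ at special places, and $X_v^4\ll(1+a_v^2)q_v$ at the others. Hence
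\begin{equation}\label{eq: fourth moment}
\sum_v(1+a_v^2)q_v^{-s}<\infty\qquad\text{and}\qquad\sum_vX_v^4q_v^{-2s}<\infty\qquad(s>1).
\end{equation}
For $\xi\in\{1,\chi\},$ the function $\log L^S(s,\Pi,\Ad\otimes\xi)$ is holomorphic in $\Re(s)>1,$ by proposition \ref{prop: A6}. By \eqref{eq: fourth moment} and the bound $X_v^2<q_v,$ the contribution of the higher prime powers converges absolutely there. So $\sum_v\xi(v)b_vq_v^{-s}$ continues holomorphically to $\Re(s)>1.$

Let $T$ be the set of special places with $\chi(v)b_v<0,$ and put
$$d_v=\chi(v)b_v+30\cdot600^2(1+a_v^2).$$
If $v$ is not special, the second term is at least $15X_v^2,$ while $|b_v|\le14X_v^2.$ Together with (1), this shows that $d_v\ge\frac12X_v^2\ge\frac12q_v^c$ for all $v\notin T.$

Suppose that $\chi\ne1.$ By (2) and the hypothesis, $T$ contains no place with $\chi(v)=-1.$ The series $\sum_{\chi(v)=-1}d_vq_v^{-s}$ therefore has positive coefficients, and it continues holomorphically to $\Re(s)>1.$ By Landau's lemma it converges there. But $\sum_{\chi(v)=-1}q_v^{c-s}$ diverges at $s=1+c.$ This contradiction shows that $\chi=1.$

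For $v\in T,$ we now have $2X_v\ge q_v^c$ by (3), and so $|b_v|\ge\frac18q_v^{2c}.$ Hence
$$
\sum_{v\in T}|b_v|q_v^{-s}\le8\sum_vb_v^2\,q_v^{-s-2c},
$$
which is finite for $s>2-2c$ by \eqref{eq: fourth moment}. It follows that $\sum_{v\notin T}d_vq_v^{-s}$ continues holomorphically to $\Re(s)>2-2c,$ and by Landau's lemma it converges there. Adding the two series, we see that $\sum_vq_v^{c-s}$ converges for $s>2-2c.$ Therefore $1+c\le2-2c.$
\end{proof}

\section{Application to poles of $L$ functions}

\begin{thm}\label{thm: main}
Let $\Pi$ be a cuspidal automorphic representation of $GL_7(\A)$ of type $G_2,$ and let $\chi$ be a Hecke character.
\begin{enumerate}
\item If $\chi$ is not of the form $|\ |^{it},$ then the complete $L$ function $L(s,\Pi,\Ad\otimes\chi)$ is entire.
\item If $\Pi_v$ is tempered for at least one place $v\notin S_\Pi,$ then $L(s,\Pi,\Ad)$ is entire.
\item In any case, $L(s,\Pi,\Ad)$ can have poles only at real zeros $c$ and $1-c$ of $L(s,\Pi)$ with $0<c\le\frac13.$ If it has such a pole, then $\Ad(t_v)$ has a real eigenvalue at least $q_v^c$ for every $v\notin S_\Pi.$
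\end{enumerate}
\end{thm}
\begin{proof}
The functional equation relates $(s,\chi)$ to $(1-s,\chi^{-1}),$ so it is enough to consider a pole $s_0$ with $\Re(s_0)\ge\frac12.$ Replacing $\chi$ by $\chi|\ |^{i\Im s_0},$ we may assume that $s_0$ is real. By proposition \ref{prop: A6}, theorem \ref{thm: divisibility} applies. Its first conclusion says that $s_0=1-c$ with $0<c\le\frac12.$ By its second, the characters $\det r_{3,2}(\sigma)=\chi^2$ and $\det r_{0,1}(\sigma)=\chi^7$ have trivial squares. Hence $\chi^2=1.$

We have $\lambda_0=\varpi_\alpha-c\varpi_\beta=\frac h2+(\frac32-c)\theta.$ So if $v\notin S_\Pi$ and $\chi_v$ is unramified, the Satake parameter of $I_v(\lambda_0)$ is conjugate in $\check G$ to
$$t_v\cdot\theta\big(\chi(v)q_v^{3/2-c}\big)\cdot q_v^{h/2}.$$
The corresponding spherical representation is unitary, by the third conclusion of theorem \ref{thm: divisibility}. By \cite{JS}, the eigenvalues of $t_v$ on $V$ have absolute value less than $q_v^{1/2}.$ So proposition \ref{prop: local} shows that $\chi(v)\Ad(t_v)$ has a real eigenvalue which is at least $q_v^c.$ By proposition \ref{prop: average}, $\chi=1$ and $c\le\frac13.$ The numerator of \eqref{eq: def of Ad} is holomorphic at $s_0,$ by lemma \ref{lem: rank one}, so $s_0$ is a zero of the denominator. This proves (1) and (3), and (2) follows from (3).
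\end{proof}

\begin{cor}
Let $F$ be totally real, and let $\Pi$ be regular algebraic and of type $G_2.$ Then $L(s,\Pi,\Ad\otimes\chi)$ is entire for every $\chi.$
\end{cor}
\begin{proof}
Since $\Pi$ is self-dual, it is tempered at almost all places \cite{Cl}.
\end{proof}

\begin{rmk}
The local factors of $L(s,\Pi\otimes\chi)$ have no poles in $\Re(s)\ge\frac12.$ So in that half plane the holomorphy statements of theorem \ref{thm: main} hold for all partial $L$ functions as well. To remove the exception in (3) for a given $\Pi,$ it would be enough to find, for each $\delta>0,$ one place $v\notin S_\Pi$ at which the eigenvalues of $t_v$ are bounded by $q_v^\delta.$
\end{rmk}

For $GL_4$ no local analysis is needed.

\begin{thm}\label{thm: GL4}
Let $\tau$ be a unitary cuspidal automorphic representation of $GL_4(\A)$ which is not essentially self-dual. Then the complete $L$ function $L(s,\tau,r_{20}\otimes\chi)$ is entire for every Hecke character $\chi.$
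\end{thm}
\begin{proof}
Suppose that there is a pole in $\Re(s)\ge\frac12.$ By proposition \ref{prop: A3A3}, theorem \ref{thm: divisibility} applies. Its second conclusion, read in the representation $r_{4,3},$ says that a twist of $\tau$ has self-dual Satake parameters. By strong multiplicity one, $\tau$ is then essentially self-dual, contrary to the hypothesis. The same argument applies to $(\wt\tau,\chi^{-1}),$ and the functional equation finishes the proof.
\end{proof}

\end{document}
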